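\documentclass[a4paper, reqno, 12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\BG}{\mathbb G}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CU}{\mathcal U}
\newcommand{\CY}{\mathcal Y}
\newcommand{\sfK}{\mathsf K}
\newcommand{\Ql}{\bar{\mathbb Q}_\ell}
\newcommand{\ul}{\underline}
\def\d{\delta}
\def\i{^{-1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

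\title[Generic cohomology]{Generic cohomology of Lusztig varieties and Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any element of a Weyl group, we construct a complex over $\BQ[t,t\i]$ that computes the cohomology of the regular semisimple Lusztig variety at $t=1$, and the Borel invariants in the cohomology of the Deligne--Lusztig variety over $\BF_q$ at $t=q$. A two-sided version of the construction accounts for all unipotent representations. We deduce that the character of each individual cohomology group of a Deligne--Lusztig variety is independent of $\ell$, and that its decomposition into unipotent characters is independent of $q$ outside a finite set. In particular, the Betti numbers of Deligne--Lusztig varieties are polynomials in $q$ for large $q$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $\BG$ be a pinned split connected reductive group over $\BZ$, with Borel subgroup $B=TU$, Weyl group $W$ and set of simple reflections $\BS$. Let $\d$ be a pinned automorphism of finite order. We write $\CB$ for the flag scheme and $O_w\subset\CB^2$ for the orbit of pairs in relative position $w$. Let $\sfK$ be an algebraically closed field and $G=\BG(\sfK)$. An endomorphism $\phi$ of $\CB_\sfK$ gives rise to the varieties
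\begin{equation}\label{eq:def}
\{B'\in\CB\colon (B',\phi(B'))\in O_w\},\qquad w\in W.
\end{equation}
For $\phi(gB)=h\d(g)B$ with $h\in G$, this is the Lusztig variety $\CY_{w,h,\d}$ of \cite{Lus79}. For $\sfK=\bar\BF_q$ and $\phi=F$, the composite of $\d$ with the $q$-power Frobenius, it is the Deligne--Lusztig variety $X_w(q)$ of \cite{DL76}, on which the finite group $G^F$ acts. Cohomology is taken with coefficients in $\Ql$, where $\ell$ is invertible in $\sfK$.

The two families have many numerical features in common. Kim \cite{Kim20} showed that the homology class of a regular semisimple Lusztig variety is obtained from that of $X_w(q)$ by putting $q=1$. He and La \cite{HL25} derived their irreducibility criterion for Lusztig varieties from a Hecke algebra computation that Digne and Michel \cite{DM06} had made for $X_w(q)$. For loop groups, He \cite{He23,He25} compared the dimensions and the irreducible components of the two kinds of varieties, and noted that no geometric connection between them is known. Such results suggest that $q$ should behave like a variable, with the Lusztig varieties lying at $q=1$.

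Already for prime powers $q$, this is an old problem. The virtual character $R_w=\sum_i(-1)^iH^i_c(X_w(q))$ is independent of $\ell$ by \cite{DL76}. Its decomposition is independent of $q$ by \cite{Lus84}, and so is that of the intersection cohomology of the closure of $X_w(q)$. Much less is known about the groups $H^i_c(X_w(q))$ themselves. They have been computed for Coxeter elements \cite{Lus76}, in rank two \cite{DMR07}, and for some further families \cite{DM06,Dud13}; see also \cite{Orl18} for $GL_n$. The answers do not depend on $q$, and this is expected in general, in line with the conjectures of \cite{BM97}. We are not aware of an earlier result in this direction that covers all types and all $w$.

We prove the following two theorems.

\begin{theorem}\label{thm:A}
\begin{enumerate}
\item For all $q$, $w$ and $i$, the character of $G^F$ on $H^i_c(X_w(q))$ has values in $\BZ$ and is independent of $\ell$.
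\item There exist a finite set $\CU$, integers $m(\nu,w,i)\geq 0$ for $\nu\in\CU$, and for every $q$ a bijection $\nu\mapsto\rho_{\nu,q}$ from $\CU$ to the set of unipotent characters of $G^F$, such that
$$\langle H^i_c(X_w(q)),\rho_{\nu,q}\rangle\geq m(\nu,w,i)\qquad\text{for all }\nu,w,i,$$
with equality for all but finitely many prime powers $q$.
\item Outside a finite set of prime powers, $\dim H^i_c(X_w(q))$ is a polynomial in $q$.
\end{enumerate}
\end{theorem}

Here $q$ runs over the powers of all primes. We do not prove that the exceptional set is empty.

We call $h\in T$ \emph{$\d$-regular semisimple} if $\mathrm{Ad}(h)\circ\d$ has no nonzero fixed vector in $\mathrm{Lie}(U)$. For $\d=1$ this is the usual notion. We write $\gr_j$ for the graded piece of weight $j$.

\begin{theorem}\label{thm:B}
Let $w\in W$. There is a bounded complex $N(w)=\bigoplus_dN(w)_d$ of free $\BQ[t,t\i]$-modules of finite rank such that
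\begin{enumerate}
\item for every prime power $q$, the space $H_r(N(w)_d|_{t=q})\otimes\Ql$ is dual to $\gr_{2d}H_c^{2d+r}(X_w(q))^{B^F}$,
\item for every $\sfK$ and every $\d$-regular semisimple $h$, the space $H_r(N(w)_d|_{t=1})\otimes\Ql$ is dual to $\gr_{2d}H_c^{2d+r}(\CY_{w,h,\d})$.
\end{enumerate}
No odd weights occur in either case. In particular, the Betti numbers of $\CY_{w,h,\d}$ are independent of $\sfK$, $h$ and $\ell$, and for all but finitely many $q$ we have
$$\dim H^i_c(X_w(q))^{B^F}\leq\dim H^i_c(\CY_{w,h,\d}).$$
\end{theorem}

The proof gives a presentation of the $G^F$-invariant algebraic correspondences between smooth compactifications of Deligne--Lusztig varieties, in which $q$ enters through a single family of relations. The presentation is a concrete form of the trace of Frobenius on the Hecke category. That unipotent representations and character sheaves arise from twisted and untwisted centers or traces of this category is known from \cite{BN09,Lus15,Ete24}. Traces twisted by a formal variable are used in link homology in \cite{BPW19}. We borrow these ideas, but the proofs below do not depend on those papers.

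\section{Galleries and walks}\label{sec:walks}

We write $A_*$ for Chow groups with rational coefficients. For a scheme over $\BZ$, this means the Chow groups of its generic fiber. These map to the Chow groups of the fiber over any field by specialization and base change, compatibly with all the operations used below \cite[\S20.3]{Ful98}. For a smooth variety $M$, we write $\Delta_M^!$ for the refined Gysin map of the diagonal. Refined Gysin maps commute with each other and with proper pushforward, are functorial, and are unchanged by base change to a regular embedding of the same codimension \cite[Theorems 6.2, 6.4, 6.5]{Ful98}.

A \emph{tower} is a composite of Zariski locally trivial bundles with fiber $\mathbb A^1$. Pullback along a tower is surjective on Chow groups \cite[Proposition 1.9]{Ful98} and bijective on cohomology. Let $(B_1,B_2)\in O_x$ and $s\in\BS$. The flags $B_3$ with $(B_2,B_3)\in\bar O_s$ form a projective line. The position of $(B_1,B_3)$ is the smaller of $x$ and $xs$ at one point of this line, and the larger one elsewhere. Hence prescribing this position defines a tower over $O_x$. The same holds if we move $B_1$ instead of $B_2$.

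For a word $a=(s_1,\dots,s_m)$ in $\BS$, put $|a|=m$ and let
$$Z_a=\{\alpha=(\alpha_0,\dots,\alpha_m)\in\CB^{m+1}\colon(\alpha_{i-1},\alpha_i)\in\bar O_{s_i}\text{ for all }i\}.$$
We write $\alpha_-=\alpha_0$, $\alpha_+=\alpha_m$ and $\partial\alpha=(\alpha_-,\alpha_+)$, and regard $Z_a$ as a scheme over $\CB^2$ via $\partial$. Each of the maps $\alpha\mapsto\alpha_\pm$ is an iterated $\mathbb P^1$-bundle. The image of $\partial$ meets only orbits $O_v$ with $\ell(v)\leq|a|$. We choose a reduced word $\ul v$ for each $v\in W$. Then $Z_{\ul v}\to\bar O_v$ is an isomorphism over $O_v$.

Let $V$ be projective over $\CB^2$ and let $y,y'$ be words. As in \cite[\S2.7]{CG97}, the convolution of $f\in A_*(Z_y\times_{\CB^2}Z_{y'})$ and $c\in A_*(Z_{y'}\times_{\CB^2}V)$ is
$$f\circ c=\pr_*\Delta_{Z_{y'}}^!(f\times c)\in A_*(Z_y\times_{\CB^2}V).$$
For $c\in A_*(V\times_{\CB^2}Z_y)$, we define $c\circ f\in A_*(V\times_{\CB^2}Z_{y'})$ symmetrically.

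\begin{lemma}\label{lem:factor}
Let $D\subset\CB^2$ be a closed union of orbits. Any class in $A_*(Z_y\times_{\CB^2}V)$ supported over $D$ is a sum of classes $f\circ c$ with $f\in A_*(Z_y\times_{\CB^2}Z_{\ul v})$ and $c\in A_*(Z_{\ul v}\times_{\CB^2}V)$, where $O_v\subset D$.
\end{lemma}

\begin{proof}
Let $O_v$ be an open orbit of $D$, and let $V_v$ be the part of $V$ over it. Stratify $\{\eta\in Z_y\colon\partial\eta\in O_v\}$ by the positions of the pairs $(\eta_i,\eta_+)$. Starting from $\partial\eta$ and choosing $\eta_1,\eta_2,\dots$ in turn, we see that each stratum $K$ is a tower over $O_v$. The part $K'$ of its closure that lies over $O_v$ is flat over $O_v$, by homogeneity. By excision, the Chow group of $Z_y\times_{\CB^2}V_v$ is therefore spanned by the flat pullbacks of classes $c_0\in A_*(V_v)$ to the schemes $K'\times_{O_v}V_v$.

Let $f$ be the class of the closure of $K$ in $Z_y\times_{\CB^2}Z_{\ul v}$, and extend $c_0$ to a class $c$ on $Z_{\ul v}\times_{\CB^2}V$. Then $f\circ c$ is defined as a class on the part over $\bar O_v$, and its restriction over $O_v$ is the flat pullback of $c_0$. Thus, after subtracting such classes, we are left with a class supported over $D\setminus O_v$. We conclude by induction on the number of orbits.
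\end{proof}

For words $a,b,y,z$, consider the projective scheme of quadrilaterals
\begin{multline*}
P(a,b;y,z)=\{(\alpha,\beta,\eta,\zeta)\in Z_a\times Z_b\times Z_y\times Z_z\colon\\
\partial\eta=(\alpha_-,\beta_-),\ \partial\zeta=(\alpha_+,\beta_+)\}.
\end{multline*}
On its Chow group, $f\circ c$ denotes convolution in the variable $\eta$, and $c\circ f$ denotes convolution in the variable $\zeta$. Let $N_0$ be the order of $W\rtimes\langle\d\rangle$ and put
$$\Lambda=\BQ[t,t\i,(t^{N_0}-1)\i].$$

\begin{definition}\label{def:M}
Let $M(a,b)$ be the quotient of $\bigoplus_yA_*(P(a,b;y,\d y))\otimes\Lambda$, where $y$ runs over all words, by the relations
\begin{equation}\label{eq:rel}
c\circ\d_*f=t^{\dim Z_{y'}-d}\,f\circ c
\end{equation}
for $f\in A_d(Z_y\times_{\CB^2}Z_{y'})$ and $c\in A_*(P(a,b;y',\d y))$. Here dimensions are those of the fibers over a field.
\end{definition}

Let $|a|=m$ and $|b|=n$. The \emph{walk} of $(\alpha,\beta)\in Z_a\times Z_b$ is the sequence $\omega=(\omega_0,\dots,\omega_{m+n})$ of the positions of
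$$(\alpha_0,\beta_0),(\alpha_0,\beta_1),\dots,(\alpha_0,\beta_n),(\alpha_1,\beta_n),\dots,(\alpha_m,\beta_n).$$
Let $C_\omega\subset Z_a\times Z_b$ be the locus with walk $\omega$. If it is nonempty, it is a tower over $O_{\omega_0}$, say of relative dimension $d_\omega$, and also a tower over $O_{\omega_{m+n}}$. We fix a total order on walks refining the componentwise Bruhat order, so that $\bigcup_{\omega'\leq\omega}C_{\omega'}$ is closed.

Let $\Omega(a,b)$ be the finite set of walks with $C_\omega\neq\emptyset$ and $\omega_{m+n}=\d(\omega_0)$. If $\omega\in\Omega(a,b)$ and $u=\omega_0$, then $C_\omega$ is a locally closed subscheme of $P(a,b;\ul u,\d\ul u)$, since $\eta$ and $\zeta$ are determined by their endpoints. Let $e_\omega$ be the class of its closure.

\begin{lemma}\label{lem:span}
The $\Lambda$-module $M(a,b)$ is spanned by the $e_\omega$ with $\omega\in\Omega(a,b)$.
\end{lemma}

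\begin{proof}
Let $M_r$ be the image of the summands with $|y|\leq r$. We show that $M_r/M_{r-1}$ is spanned by the $e_\omega$ with $\ell(\omega_0)=r$.

By Lemma \ref{lem:factor}, a class on $P(a,b;y,\d y)$ is a sum of classes $f\circ c$ with $y'=\ul v$ and $\ell(v)\leq|y|$. By \eqref{eq:rel}, each of them equals a power of $t$ times a class on $P(a,b;\ul v,\d\ul v)$. So it suffices to consider $P=P(a,b;\ul u,\d\ul u)$ with $\ell(u)=r$.

The same argument shows that a class on $P$ supported where $\partial\eta\notin O_u$ lies in $M_{r-1}$. Now take a class supported where $\partial\zeta\notin O_{\d(u)}$. We apply Lemma \ref{lem:factor} to the variable $\zeta$, using the reduced words $\d\ul v$. The class is then a sum of classes $c\circ\d_*f$ with $f\in A_*(Z_{\ul v}\times_{\CB^2}Z_{\ul u})$ and $v<u$, and it lies in $M_{r-1}$ by \eqref{eq:rel}. By excision, $A_*(P)\to M_r/M_{r-1}$ thus factors through $A_*(P^\circ)$, where $P^\circ$ is the open set on which $\partial\eta\in O_u$ and $\partial\zeta\in O_{\d(u)}$. This open set is the union of the $C_\omega$ with $\omega\in\Omega(a,b)$ and $\omega_0=u$.

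For $\lambda\in X^*(T)$, let $x_\lambda^\pm$ be the pullback under $\alpha_\pm$ of the first Chern class of the line bundle on $\CB$ attached to $\lambda$. In \eqref{eq:rel}, let $f$ be the divisor class on the diagonal of $Z_{\ul u}$ obtained by pulling back this line bundle along the first flag. We find that
\begin{equation}\label{eq:divisor}
(x^+_{\d\lambda}-t\,x^-_\lambda)\cap c=0\quad\text{in }M(a,b),\qquad\text{for all }c\in A_*(P).
\end{equation}
Over an orbit in $\CB^2$, the line bundles coming from the two flags agree up to the action of an element of $W$. On $C_\omega$, both $\alpha_-$ and $\alpha_+$ are in a fixed position with respect to $\beta_+$. So there is $v\in W$ with
\begin{equation}\label{eq:v}
x^+_{\mu}=x^-_{v\mu}\quad\text{on }C_\omega,\qquad\text{for all }\mu\in X^*(T).
\end{equation}
Filter the image of $A_*(P^\circ)\otimes\Lambda$ according to the order on walks. The graded piece indexed by $\omega$ is a quotient of $A_*(C_\omega)\otimes\Lambda$, in which the images of the operators $x^-_{v\d\lambda}-t\,x^-_\lambda$ vanish, by \eqref{eq:divisor} and \eqref{eq:v}. Since $(v\d)^{N_0}=1$, the endomorphism $v\d-t$ of $X^*(T)\otimes\Lambda$ is invertible. Hence the images of all the $x^-_\lambda$ vanish. But $C_\omega$ is a tower over $\CB$ via $\alpha_-$, so $A_*(C_\omega)$ is spanned by polynomials in the $x^-_\lambda$ applied to $[C_\omega]$. The graded piece is therefore spanned by $e_\omega$.
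\end{proof}

\section{Correspondences and the generic algebra}\label{sec:algebra}

Let $\phi$ be one of the two kinds of endomorphisms in the introduction, and put
$$X_a^\phi=\{\alpha\in Z_{a,\sfK}\colon\alpha_+=\phi(\alpha_-)\}.$$
For $I\subset\{1,\dots,|a|\}$, let $a_I$ be the word obtained by deleting the letters in $I$. We identify $Z_{a_I}$ with the locus in $Z_a$ where $\alpha_{i-1}=\alpha_i$ for $i\in I$. Let $\mathring X_a^\phi$ be the complement in $X^\phi_a$ of the $X^\phi_{a_I}$ with $I\neq\emptyset$. For $a=\ul w$, this is the variety \eqref{eq:def}. The closed cover of the boundary gives a spectral sequence
\begin{equation}\label{eq:ss}
E_1^{r,j}=\bigoplus_{|I|=r}H^j(X^\phi_{a_I})\ \Longrightarrow\ H_c^{r+j}(\mathring X^\phi_a),
\end{equation}
whose first differential is an alternating sum of restriction maps.

In the rest of this section, $\sfK=\bar\BF_q$ and $X_a=X_a^F$. Since $\alpha\mapsto\alpha_+$ is smooth and $dF=0$, the variety $X_a$ is smooth and projective of pure dimension $|a|$. By purity \cite{Del80}, \eqref{eq:ss} degenerates at $E_2$, and $E_2^{r,j}=\gr_jH_c^{r+j}(\mathring X_a)$.

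We write $H_*$ for Borel--Moore homology and ignore Tate twists. Let $\Gamma_y\colon Z_y\to Z_y\times Z_{\d y}$ be the graph of $F$. The locus $\zeta=F(\eta)$ in $P(a,b;y,\d y)_\sfK$ projects to $X_a\times X_b$. For $c\in A_*(P(a,b;y,\d y))$, we define
$$\theta_q(c)=\pr_*\Gamma_y^!(c_\sfK)\in A_*(X_a\times X_b).$$
This class is $G^F$-invariant, because the connected group $G$ acts trivially on the Chow group of $P(a,b;y,\d y)_\sfK$. We use the same symbol for its homology class, and for the induced map $H^*(X_b)\to H^*(X_a)$.

\begin{lemma}\label{lem:slide}
The map $\theta_q$ respects the relations \eqref{eq:rel} with $t=q$.
\end{lemma}

\begin{proof}
Let $Z=Z_{\d y}\times Z_{y'}$, and let $S\subset Z$ be defined by $\partial\zeta=F(\partial\eta')$. The scheme $P(a,b;y',\d y)$ maps to $Z$. For $e\in A_*(S)$, let $\langle c,e\rangle$ be the pushforward of $\Delta_Z^!(c\times e)$ to $X_a\times X_b$.

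The embedding $\Gamma_y$ is the base change of the diagonal of $Z_{\d y}$ along $F\times1$. So $\theta_q(f\circ c)$ is obtained from $c\times f$ by applying $\Delta_Z^!$, where $f$ is mapped to $Z$ by $F\times1$. Thus
$$\theta_q(f\circ c)=\langle c,(F\times1)_*f\rangle.$$
In the same way, $\theta_q(c\circ\d_*f)$ is obtained by intersecting $c$ with $\d_*f$ along the composite of the map to $Z$ with the flat map $1\times F\colon Z\to Z_{\d y}\times Z_{\d y'}$. By \cite[Propositions 8.1.1, 8.1.2]{Ful98},
$$\theta_q(c\circ\d_*f)=\langle c,(1\times F)^*\d_*f\rangle.$$
As $f$ has dimension $d$ and is defined over the prime field, we have $(F\times F)_*f=q^d\d_*f$. As $1\times F$ is finite, flat and radicial, $(1\times F)^*(1\times F)_*$ is multiplication by its degree $q^{\dim Z_{y'}}$. Hence $(1\times F)^*\d_*f=q^{\dim Z_{y'}-d}(F\times1)_*f$ in $A_*(S)$.
\end{proof}

Let $c\in A_*(P(a,b;y,\d y))$ and $c'\in A_*(P(b,b';y',\d y'))$. Gluing two quadrilaterals along their common side, and then forgetting that side, gives a class
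$$c*c'=\pr_*\Delta_{Z_b}^!(c\times c')\in A_*(P(a,b';yy',\d(yy'))).$$

\begin{lemma}\label{lem:compose}
The correspondence $\theta_q(c*c')$ is the composite of $\theta_q(c)$ and $\theta_q(c')$.
\end{lemma}

\begin{proof}
Consider the smooth varieties
\begin{align*}
Q&=\{(\eta,\beta,\zeta)\in Z_y\times Z_b\times Z_{\d y}\colon\partial\beta=(\eta_+,\zeta_+)\},\\
Q'&=\{(\eta',\beta',\zeta')\in Z_{y'}\times Z_b\times Z_{\d y'}\colon\partial\beta'=(\eta'_-,\zeta'_-)\}.
\end{align*}
The class $c\times c'$ lives on a scheme over $Q\times Q'$. In $Q\times Q'$, let $D_1$ be given by $\beta=\beta'$, let $D_2$ be given by $\zeta=F(\eta)$ and $\zeta'=F(\eta')$, and let $D=D_1\cap D_2$. These three schemes are iterated $\mathbb P^1$-bundles over $Z_b$, $X_b\times X_b$ and $X_b$. So they are smooth, and their dimensions are
$$\dim\CB+|b|+2|yy'|,\qquad 2|b|+|yy'|,\qquad |b|+|yy'|.$$
The embeddings $D_1\subset Q\times Q'$ and $D\subset D_1$ are base changes of $\Delta_{Z_b}$ and $\Gamma_{yy'}$. The embeddings $D_2\subset Q\times Q'$ and $D\subset D_2$ are base changes of $\Gamma_y\times\Gamma_{y'}$ and $\Delta_{X_b}$. In all four cases the codimension is preserved. By functoriality,
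$$\Gamma_{yy'}^!\,\Delta_{Z_b}^!(c\times c')=\Delta_{X_b}^!(\Gamma_y^!c\times\Gamma_{y'}^!c'),$$
both sides being the refined Gysin pullback along $D\subset Q\times Q'$. It remains to push forward to $X_a\times X_{b'}$.
\end{proof}

\begin{lemma}\label{lem:basis}
The classes $\theta_q(e_\omega)$ with $\omega\in\Omega(a,b)$ form a basis of $H_*(X_a\times X_b)^{G^F}$.
\end{lemma}

\begin{remark}
Stratifying a product of Deligne--Lusztig varieties by relative positions in order to compute its invariant cohomology is a method of \cite{DL76} and \cite[Chapter 2]{Lus84}.
\end{remark}

\begin{proof}
The variety $X_a\times X_b$ is the union of the strata
$$C_\omega^F=\{(\alpha,\beta)\in C_\omega\colon(\alpha_+,\beta_+)=F(\alpha_-,\beta_-)\},\qquad\omega\in\Omega(a,b).$$
Fix $\omega$ and put $u=\omega_0$. The map $\epsilon\colon C_\omega\to O_{\d(u)}$ is smooth, so $C_\omega$ is transversal to the graph of $F$. Hence $C^F_\omega$ is smooth of pure dimension $d_\omega$.

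We claim that $H^*(C_\omega^F)^{G^F}$ is one-dimensional. Let $\xi=(B,uB)\in O_u$. Its stabilizer $H$ is a connected solvable group with maximal torus $T$. Let $K$ be the fiber of $C_\omega$ over $\xi$, which is a tower over a point, and put
\begin{align*}
\hat C&=\{(g,\kappa)\in G\times K\colon g\i F(g)F(\xi)=\epsilon(\kappa)\},\\
\hat K&=\{(g,\kappa)\in G\times K\colon gF(\xi)=\epsilon(\kappa)\}.
\end{align*}
By Lang's theorem, $\hat C$ is a $G^F$-torsor over $\hat K$. Since $\hat K$ is an $F(H)$-torsor over $K$, we get
$$\dim H^*(\hat C)^{G^F}=\dim H^*(\hat K)=\dim H^*(T).$$
On the other hand, $(g,\kappa)\mapsto g\kappa$ makes $\hat C$ a $G^F$-equivariant $H$-torsor over $C_\omega^F$, whose associated line bundles have Chern classes $x_\lambda^-$. On $C_\omega^F$ we have $q\,x^-_\lambda=x^+_{\d\lambda}=x^-_{v\d\lambda}$ by \eqref{eq:v}. As $q$ is not an eigenvalue of $v\d$, all the $x_\lambda^-$ vanish there. The Gysin sequences now give
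$$\dim H^*(\hat C)^{G^F}=\dim H^*(C^F_\omega)^{G^F}\cdot\dim H^*(T),$$
and the claim follows.

By Poincar\'e duality, $H_*(C_\omega^F)^{G^F}$ is spanned by the fundamental class, which has even degree. So the long exact sequences of the stratification break up on invariants, and the classes of the closures of the $C_\omega^F$ form a basis of $H_*(X_a\times X_b)^{G^F}$. The class $\theta_q(e_\omega)$ comes from $\bigcup_{\omega'\leq\omega}C_{\omega'}^F$, and by transversality it restricts to the fundamental class of $C_\omega^F$. The transition matrix is therefore unitriangular.
\end{proof}

Fix a finite set $\Sigma$ of words that contains all the $\ul w$ and is closed under deleting letters. Put $X=\bigsqcup_{a\in\Sigma}X_a$ and $E=\bigoplus_{a,b\in\Sigma}M(a,b)$.

\begin{proposition}\label{prop:E}
The module $E$ is free over $\Lambda$ with basis $\{e_\omega\}$. The product $e_\omega e_{\omega'}=e_\omega*e_{\omega'}$, taken to be zero if the middle words differ, makes it an associative unital algebra. For every $q$, the map $\theta_q$ induces an isomorphism of algebras
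$$E|_{t=q}\otimes\Ql\cong\End_{G^F}(H^*(X)).$$
The projections to the summands $H^*(X_a)$ and the restriction maps $H^*(X_a)\to H^*(X_{a_I})$ are the images of elements of $E$ that do not depend on $q$ or $\ell$.
\end{proposition}

\begin{proof}
The $e_\omega$ span $E$ by Lemma \ref{lem:span}. By Lemmas \ref{lem:slide} and \ref{lem:basis}, the coefficients of a linear relation among them vanish at every prime power, hence are zero. The same lemmas and the K\"unneth formula show that $\theta_q$ is bijective. It is multiplicative by Lemma \ref{lem:compose}.

The graph of $Z_{a_I}\subset Z_a$ is a subscheme of $P(a_I,a;\emptyset,\emptyset)$. By transversality, $\theta_q$ sends its class to the graph of $X_{a_I}\subset X_a$. This gives the last assertion, the projections being the case $I=\emptyset$. Finally, an identity in $E$ holds as soon as it holds at every prime power. This applies to associativity and to the unit.
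\end{proof}

\section{Regular semisimple elements}\label{sec:rs}

The ring $\Lambda$ cannot be specialized at $t=1$. Its denominators were needed only to eliminate the classes $x^-_\lambda$, so we can avoid them by fixing one flag.

Let $Z_y^B=\{\eta\in Z_y\colon\eta_-=B\}$, which is smooth and projective of dimension $|y|$. Let $P^B(b;y,z)$ be the locus $\alpha=B$ in $P(\emptyset,b;y,z)$. Define $N_b$ as in Definition \ref{def:M}, with $\BQ[t,t\i]$, $Z^B_y$ and $P^B(b;y,z)$ in place of $\Lambda$, $Z_y$ and $P(a,b;y,z)$. We place $A_k(P^B(b;y,\d y))$ in degree $k-|y|$. The relations are homogeneous, so $N_b$ is graded. For $\omega\in\Omega(\emptyset,b)$, let $C_\omega^B$ be the locus $\alpha=B$ in $C_\omega$, and let $e^B_\omega\in N_b$ be the class of its closure. It has degree $d_\omega$.

In this section, either $\phi=F$ and $\tau=q$, or $\phi=h\d$ with $h$ a $\d$-regular semisimple element and $\tau=1$. In the second case $\phi$ acts on $U$ by $g\mapsto h\d(g)h\i$. In both cases $\phi$ fixes $B\in\CB$. Intersecting with the graph of $\phi\colon Z_y^B\to Z^B_{\d y}$ and projecting to $\beta$ defines
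$$\theta_\phi\colon A_*(P^B(b;y,\d y))\to H_*(X_b^\phi).$$

\begin{proposition}\label{prop:N}
The module $N_b$ is free over $\BQ[t,t\i]$ with basis $\{e_\omega^B\}$. The map $\theta_\phi$ identifies $N_b|_{t=\tau}\otimes\Ql$ with $H_*(X_b^F)^{B^F}$ in the first case, and with $H_*(X_b^{h\d})$ in the second.
\end{proposition}

\begin{proof}
The proof of Lemma \ref{lem:factor} applies to the $Z_y^B$, with the $B$-orbits on $\CB$ in place of the $G$-orbits on $\CB^2$. So does the reduction to $P^\circ$ in the proof of Lemma \ref{lem:span}, which inverts only $t$. Now $C_\omega^B$ is a tower over a Schubert cell, so its Chow group is spanned by its fundamental class. Hence the $e_\omega^B$ span $N_b$.

The proof of Lemma \ref{lem:slide} uses two properties of $\phi$: it is finite, flat and radicial of degree $\tau^{|y'|}$ on $Z^B_{y'}$, and $(\phi\times\phi)_*f=\tau^d\d_*f$. Both hold for $\phi=h\d$, the second because $T$ acts trivially on Chow groups. So $\theta_\phi$ is defined on $N_b|_{t=\tau}$ in both cases.

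The map $g\mapsto g\i\phi(g)$ from $U$ to $U$ is a torsor under the finite group $U^\phi$. For $\phi=F$ this is Lang's theorem. For $\phi=h\d$, the map $1-\phi$ is a linear isomorphism on each quotient of the height filtration of $U$, so the map is an isomorphism and $U^\phi=1$.

Let $u=\omega_0$ and $C_\omega^\phi=C^B_\omega\cap X_b^\phi$, a scheme-theoretic intersection. We form $\hat C$ and $\hat K$ as in the proof of Lemma \ref{lem:basis}, with $U$, $\phi$ and $\xi=uB\in\CB$ in place of $G$, $F$ and $(B,uB)$. The stabilizer $H$ of $\xi$ in $U$ is smooth, connected and unipotent. As before, $\hat K$ is a $\phi(H)$-torsor over a tower of dimension $d_\omega$, and $\hat C$ is both a $U^\phi$-torsor over $\hat K$ and an $H$-torsor over $C^\phi_\omega$. It follows that $C_\omega^\phi$ is smooth of the expected dimension $d_\omega$, and that $H^*(C_\omega^\phi)^{U^\phi}$ is one-dimensional.

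The last paragraph of the proof of Lemma \ref{lem:basis} now shows that the $\theta_\phi(e^B_\omega)$ form a basis of $H_*(X_b^\phi)^{U^\phi}$. For $\phi=F$ these classes are fixed by $B^F$, so the invariants under $U^F$ and $B^F$ agree. Freeness follows as in Proposition \ref{prop:E}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $b=\ul w$. Pushforward along the embeddings $Z_{b_J}\subset Z_{b_I}$, for $I\subset J$, commutes with the convolutions in \eqref{eq:rel} and with $\theta_\phi$. With the usual signs, we obtain a complex $N(w)$ of graded free modules whose term in homological degree $r$ is $\bigoplus_{|I|=r}N_{b_I}$. By Proposition \ref{prop:N}, its fiber at $t=\tau$ is dual to the $E_1$-page of \eqref{eq:ss}, of which we take the $B^F$-invariants if $\phi=F$. This proves (1).

For (2), choose a finitely generated subfield of $\sfK$ over which $h$ is defined. Each $X^{h\d}_{b_I}$ has no odd homology, and its even homology is spanned by cycles defined over that field. The Galois group therefore acts on $E_1^{r,2d}$ by the $(-d)$-th power of the cyclotomic character, which has infinite order. So \eqref{eq:ss} degenerates at $E_2$, and $E_2^{r,2d}$ is the piece of weight $2d$.

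For the final inequality, note that the dimension of the homology of $N(w)_d|_{t=\tau}$ is upper semicontinuous in $\tau$, and takes its minimal value for all but finitely many $\tau$.
\end{proof}

\begin{remark}
Counting walks shows that the graded Euler characteristic of $N(w)$ is $\sum_{x\in W}[T_wT_{\d(x)}:T_x]$, where the parameter of the Iwahori--Hecke algebra records the degree $d$. This is the polynomial of \cite[Lemma 8.6]{DM06} that is used in \cite{HL25}.
\end{remark}

\section{Main theorem}\label{sec:main}

We prove Theorem \ref{thm:A} for arbitrary words and for each weight separately. Recall that $\Sigma$ may be chosen to contain any given word.

By the proof of Lemma \ref{lem:factor}, each $X_a$ is stratified by $G^F$-equivariant towers over the varieties $X_v(q)$. Together with \eqref{eq:ss}, this shows that the irreducible constituents of $H^*(X)$ are exactly those of the groups $H^i_c(X_v(q))$, that is, the unipotent representations.

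We first recover the cohomological degree inside $E$. Let $\chi_q$ act on $H^j(X_a)$ by the scalar $j-|a|$. For $\omega\in\Omega(a,b)$, put $\deg e_\omega=|a|+|b|-2d_\omega$. Since $\theta_q(e_\omega)$ is a cycle of dimension $d_\omega$, we have
$$[\chi_q,\theta_q(e_\omega)]=(\deg e_\omega)\,\theta_q(e_\omega).$$
This holds for all $q$, so $\deg$ is a grading of the algebra $E$. Let $D$ be the derivation $e_\omega\mapsto(\deg e_\omega)e_\omega$. A derivation of a semisimple algebra $R$ in characteristic zero is the commutator with a unique element of $[R,R]$. By the hard Lefschetz theorem \cite{Del80} for a $G^F$-invariant ample class, $\chi_q$ has trace zero on each isotypic component of $H^*(X)$. Hence
\begin{equation}\label{eq:chi}
\chi_q\text{ is the element of }[E|_{t=q},E|_{t=q}]\text{ that induces }D.
\end{equation}
In particular, $\chi_q$ lies in the $\BQ$-algebra $E|_{t=q}$ and does not depend on $\ell$.

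\begin{theorem}\label{thm:ell}
For all $q$, $a\in\Sigma$ and $i,j$, the character of $G^F$ on $\gr_jH^i_c(\mathring X_a)$ has values in $\BZ$ and is independent of $\ell$.
\end{theorem}

\begin{remark}
The passage from algebraic projectors to independence of $\ell$ is the argument of Katz and Messing \cite{KM74}.
\end{remark}

\begin{proof}
The algebra $R=E|_{t=q}$ is semisimple by Proposition \ref{prop:E}. By that proposition and \eqref{eq:chi}, it contains the projectors to all the $H^j(X_b)$ and all the restriction maps, as elements independent of $\ell$. Thus the $j$-th row of the $E_1$-page of \eqref{eq:ss} is $L^\bullet\otimes_RH^*(X)$, for a complex $L^\bullet$ of right $R$-modules that is independent of $\ell$. As $R$ is semisimple, we may write $H^{i-j}(L^\bullet)\cong\bigoplus_k\varepsilon_kR$ with idempotents $\varepsilon_k$, and then
$$\gr_jH^i_c(\mathring X_a)\cong\bigoplus_k\varepsilon_kH^*(X).$$
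Let $\sigma\in R$ act on $H^n(X)$ by $(-1)^n$. For $g\in G^F$, the trace of $g$ on $\varepsilon_kH^*(X)$ is the alternating trace of $g\varepsilon_k\sigma$ on $H^*(X)$. This operator is induced by an algebraic cycle on $X\times X$ with rational coefficients, which does not depend on $\ell$. By the Lefschetz trace formula, its alternating trace is its intersection number with the diagonal. So the character values are rational and independent of $\ell$. They are also algebraic integers.
\end{proof}

\begin{theorem}\label{thm:q}
There exist a finite set $\CU$, integers $m(\nu,a,i,j)\geq0$, and for every $q$ a bijection $\nu\mapsto\rho_{\nu,q}$ from $\CU$ to the set of unipotent characters of $G^F$, such that
$$\langle\gr_jH^i_c(\mathring X_a),\rho_{\nu,q}\rangle\geq m(\nu,a,i,j)\qquad\text{for all }\nu\in\CU,\ a\in\Sigma\text{ and }i,j,$$
with equality for all but finitely many $q$. The alternating sums over $i$ of the two sides agree for every $q$.
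\end{theorem}

\begin{proof}
We follow Tits' deformation argument. Let $\mathfrak d\in\Lambda$ be the discriminant of the trace form of $E$. It does not vanish at any prime power, since $E|_{t=q}$ is semisimple. So $E\otimes\BQ(t)$ is semisimple. Choose a finite extension $K$ of $\BQ(t)$ that splits it, and let $\CU$ index the simple modules of $E\otimes K$. Let $\Lambda'$ be the integral closure of $\Lambda[\mathfrak d\i]$ in $K$, which is a Dedekind domain, and put $E'=E\otimes_\Lambda\Lambda'$. Choose an $E'$-stable lattice $V_\nu$ in each simple module. Then $E'$ is contained in the order $\prod_\nu\End_{\Lambda'}(V_\nu)$. Its discriminant is a unit, so
$$E'=\prod_{\nu\in\CU}\End_{\Lambda'}(V_\nu).$$

For each $q$, choose a homomorphism $\Lambda'\to\Ql$ sending $t$ to $q$, and let $V_{\nu,q}$ be the resulting specialization of $V_\nu$. By Proposition \ref{prop:E}, the $V_{\nu,q}$ are the distinct simple modules of $\End_{G^F}(H^*(X))$. We define $\rho_{\nu,q}$ by the decomposition
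$$H^*(X)\cong\bigoplus_{\nu\in\CU}\rho_{\nu,q}\otimes V_{\nu,q}.$$

Let $\chi$ be the element of $[E\otimes K,E\otimes K]$ that induces $D$. It lies in $E'$, because derivations of a matrix algebra over a local $\BQ$-algebra are induced by traceless matrices. By \eqref{eq:chi}, it specializes to $\chi_q$. The operator $D$ is diagonalizable with integer eigenvalues, and $\chi$ is traceless on each $V_\nu$. Hence $\chi$ is diagonalizable with rational eigenvalues, and its spectral projectors lie in $E'$. Let $V_\nu(b,j)$ be the direct summand of $V_\nu$ cut out by the idempotent of the word $b$ and the condition $\chi=j-|b|$. It specializes to the multiplicity space of $\rho_{\nu,q}$ in $H^j(X_b)$.

The elements of $E$ that give the restriction maps define differentials on
$$\bigoplus_{|I|=r}V_\nu(a_I,j),\qquad 0\leq r\leq|a|.$$
Their composites vanish, because they vanish for every $q$. This is a complex of finitely generated projective $\Lambda'$-modules, and it specializes to the $\rho_{\nu,q}$-multiplicity space in the $j$-th row of \eqref{eq:ss}. Let $m(\nu,a,i,j)$ be the dimension of its cohomology over $K$ in degree $i-j$. Under specialization, the Euler characteristic is constant and the ranks of the differentials can only drop. They drop at finitely many maximal ideals of $\Lambda'$. Only finitely many triples $(\nu,a,j)$ give a nonzero complex, so the theorem follows.
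\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For (1) and (2), take $a=\ul w$ in Theorems \ref{thm:ell} and \ref{thm:q} and sum over $j$. For (3), recall from \cite[Theorem 7.1 and Proposition 7.5]{DL76} that $R_w(1)$ is a polynomial in $q$, and that every unipotent character $\rho$ satisfies
$$\rho(1)=|W|\i\sum_{w\in W}\langle R_w,\rho\rangle R_w(1).$$
By the last assertion of Theorem \ref{thm:q}, $\langle R_w,\rho_{\nu,q}\rangle$ is independent of $q$. So $\rho_{\nu,q}(1)$ is a polynomial in $q$, and (3) follows from (2).
\end{proof}

The conjectures of \cite{BM97} predict, for certain words $a$, that the groups $H^i_c(\mathring X_a)$ are pairwise disjoint as representations of $G^F$. Up to finitely many exceptions, it is enough to check this over one finite field.

\begin{corollary}
Let $a$ be a word. If the groups $H^i_c(\mathring X_a)$ are pairwise disjoint for one prime power $q$, then they are pairwise disjoint, with the same multiplicities, for all but finitely many prime powers.
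\end{corollary}

\begin{proof}
By the inequality in Theorem \ref{thm:q}, for each $\nu$ the sum $\sum_jm(\nu,a,i,j)$ vanishes unless $i$ is the degree in which $\rho_{\nu,q}$ occurs. In that degree it equals the multiplicity of $\rho_{\nu,q}$, since the alternating sums agree.
\end{proof}

\end{document}
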